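\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CM}{\mathbb{CM}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\eps}{\epsilon}

\title{Random 5-regular graphs are 3-colourable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the chromatic number of the random $d$-regular graph for small $d$. We prove that a random $5$-regular graph is $3$-colourable with high probability. This was previously known only under an unproved hypothesis on the maximum of a function of four variables. We also determine the chromatic number for $d=7,8,12,17,22$. The proof compares the configuration model with a model that is harder to colour, but in which the graph can be coloured by a subcritical exploration process.
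\end{abstract}

\section{Introduction}

Fix an integer $d\geq 3$, and let $n$ tend to infinity with $dn$ even. Attach $d$ half-edges to each element of $[n]=\{1,\dots,n\}$. A uniformly random perfect matching of the half-edges defines a multigraph $\CM_{n,d}$, the \emph{configuration model}. It is simple with probability bounded away from zero, and conditioned on this event it is a uniformly random $d$-regular graph $\G_{n,d}$~\cite{Bol}. An event holds \emph{with high probability} (whp) if its probability tends to $1$.

The chromatic number of $\G_{n,d}$ is known up to an error of one.

\begin{theorem}[Kemkes, P\'erez-Gim\'enez and Wormald~\cite{KPW}]\label{thm:KPW}
Let $k$ be the least integer with $d<2(k-1)\log(k-1)$. Then whp $\chi(\G_{n,d})\in\{k-1,k\}$. If also $d>(2k-3)\log (k-1)$, then whp $\chi(\G_{n,d})=k$.
\end{theorem}

The smallest degree for which the choice between the two values has remained open is $d=5$. Our main result settles this case.

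\begin{theorem}\label{thm:five}
With high probability, $\chi(\G_{n,5})=3$.
\end{theorem}

A simpler version of the argument gives a criterion for any number $q\geq3$ of colours. Start with a list of $q-1$ colours from $[q]$. Repeatedly draw a uniform colour from $[q]$, and remove it from the list if it is there. Let $Y_q$ be the number of draws until one colour is left.

\begin{theorem}\label{thm:general}
Let $q,d\geq 3$ satisfy
\begin{equation}\label{eq:criterion}
\bE[\min(i,Y_q)]>i-\frac{i(i+1)}{2(d-1)}\qquad\text{for all }1\leq i\leq d-1 .
\end{equation}
Then whp $\chi(\G_{n,d})\leq q$.
\end{theorem}

\begin{corollary}\label{cor:values}
For $d=7,8,12,17,22$, whp $\chi(\G_{n,d})$ equals $4,4,5,6,7$, respectively.
\end{corollary}

\begin{remark}
Together with Theorem~\ref{thm:KPW} and~\cite{SW}, this determines the chromatic number for every $d\leq 12$ except $d=9$. Theorem~\ref{thm:five} does not follow from Theorem~\ref{thm:general}: for $q=3$, $d=5$ and $i=4$, the two sides of~\eqref{eq:criterion} are $40/27$ and $3/2$.
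\end{remark}

\begin{remark}[The method]
Part of our argument resembles the work of Coulson and Perarnau~\cite{CP} on subcritical random graphs with given degrees. They set aside vertices of small total degree, and show that the number of open half-edges in an exploration of the rest has negative drift. They control the exploration by exponential tilting and by switchings.

In a regular graph the drift is positive. However, forcing some half-edges to be matched among themselves can only make colouring harder, up to a negligible error (Section~\ref{sec:split}). We use this freedom adaptively while colouring the explored vertices, and close so many half-edges that the drift becomes negative (Sections~\ref{sec:batch} and~\ref{sec:pairs}). This gives a colouring with $o(n)$ monochromatic edges. As in~\cite{CP}, the negative drift can absorb an exceptional set of small total degree. In Section~\ref{sec:exact} we use this room, and a switching argument, to remove the monochromatic edges. The proof does not give a colouring algorithm for $\G_{n,d}$.
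\end{remark}

\subsection{Previous work}

Achlioptas and Moore~\cite{AM}, refining the list-colouring analysis of Achlioptas and Molloy~\cite{AMol}, showed that $\G_{n,4}$ is $3$-colourable with probability bounded away from zero. Shi and Wormald~\cite{SW} proved that whp $\chi(\G_{n,4})=3$ and $\chi(\G_{n,6})=4$. Coja-Oghlan, Efthymiou and Hetterich~\cite{CEH} found the exact value for most sufficiently large degrees.

The $3$-colourability of $\G_{n,5}$ was predicted with the cavity method by Krzakala, Pagnani and Weigt~\cite{KrPW}. The closest result to ours is due to D\'iaz, Kaporis, Kemkes, Kirousis, P\'erez and Wormald~\cite{DKKKPW}. They applied the second moment method to a special class of colourings. Assuming a \emph{maximum hypothesis} about a function of four variables, which they tested numerically, they obtained $3$-colourability with probability bounded away from zero. In~\cite{KPW} this was improved to probability $1-o(1)$ under the same hypothesis. We do not use the hypothesis.

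Our comparison inequality comes from the interpolation method of Bayati, Gamarnik and Tetali~\cite{BGT}, in the form given by Salez~\cite{Sal} for prescribed degrees. The idea of combining interpolation with a greedy algorithm on a modified model is due to Achlioptas, Hassani, Macris and Urbanke~\cite{AHMU}. They used spatial coupling to obtain colourings with $o(n)$ monochromatic edges in Erd\H{o}s--R\'enyi graphs. Condition~\eqref{eq:admissible} below is an analogue of the area condition in the theory of spatial coupling~\cite{KRU}, and our process resembles frozen percolation~\cite{Ald}.

The trade between two perturbations in Section~\ref{sec:switch} follows Aizenman and Grimmett~\cite{AG}. Section~\ref{sec:remove} adapts ideas from the recent work on the satisfiability conjecture, namely Carenini's Poisson interpolation between constraints of different lengths~\cite{Car} and the deletion estimates for random $k$-SAT in~\cite{OAI,Pan}. We prove all the versions that we need.

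\section{A splitting inequality}\label{sec:split}

Fix $q\geq3$. For a multigraph $G$, let $D(G)$ be the least number of monochromatic edges in a map $V(G)\to[q]$. A \emph{system} $\cS$ consists of a multigraph $G$ and some disjoint sets of half-edges attached to its vertices, called \emph{pools}. To complete $\cS$, we add to $G$ an independent uniformly random maximum matching of each pool. Let $\Phi(\cS)$ be the expected value of $D$ for the completed graph.

We say that we can \emph{pass from $\cS$ to a random system $\cS'$ at cost $x$} if $\Phi(\cS)\leq\bE[\Phi(\cS')]+x$. Expected costs add along any sequence of such steps, even if each step is chosen according to the earlier outcomes.

\begin{lemma}\label{lem:split}
We can split a pool $P$ into any two pools $P_1,P_2$ at cost $O(|P|^{2/3})$.
\end{lemma}

\begin{proof}
Let $\cS'$ be the split system, and condition on the matchings of the other pools. Let $F(i,j,k)$ be the expected value of $D$ after adding a uniformly random matching with $i$ edges inside $P_1$, $j$ edges inside $P_2$ and $k$ edges across.

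Given such a matching, call two half-edges equivalent if their vertices have equal colours in every optimal colouring. A new edge increases $D$ by $1$ if its ends are equivalent, and by $0$ otherwise. Let $\mu_r$ be the distribution of the class of a uniform unmatched half-edge of $P_r$, and suppose that each part has at least $w$ unmatched half-edges. On average, a random edge across increases $D$ by $\langle\mu_1,\mu_2\rangle$, and a random edge inside $P_r$ increases it by at least $\|\mu_r\|^2-1/w$. Hence
\begin{equation}\label{eq:convex}
F(i,j,k+1)\leq \tfrac12F(i+1,j,k)+\tfrac12F(i,j+1,k)+1/w .
\end{equation}

Let $w=\lceil|P|^{2/3}\rceil$, and condition on the numbers $(i,j,k)$ for the random maximum matching of $P$. If $k\leq2w$, then $F(i,j,k)\leq \Phi(\cS')+2w$. Otherwise remove $2w$ edges across, and apply~\eqref{eq:convex} repeatedly to move each of the others into a random part. The number of unmatched half-edges in $P_1$ performs a simple random walk of at most $|P|$ steps. By Kolmogorov's inequality it moves by $w$ with probability at most $|P|/w^2$. If it does, we stop and use $F\leq\Phi(\cS')+|P|$. If it does not, we reach $k=0$, where $F\leq\Phi(\cS')$. The total error is at most $2w+|P|/w+|P|^2/w^2$.
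\end{proof}

\begin{lemma}\label{lem:expose}
Let $P$ be a pool and $C\subseteq P$.
\begin{enumerate}
\item[(i)] Adding or deleting one edge, or one half-edge of $P$, changes $\Phi$ by at most $1$.
\item[(ii)] If $|C|\leq|P|/2$, we can join the half-edges of $C$ to distinct uniformly random half-edges of $P\setminus C$ at cost $O(1+|C|^2/|P|)$.
\item[(iii)] Let $C_1,\dots,C_q$ partition $C$. Let $R_1,\dots,R_q$ be random disjoint subsets of $P\setminus C$ whose joint law is invariant under permutations of $P\setminus C$. We can join each $C_c$ to $R_c$ by a uniformly random maximum matching, and delete the unmatched elements of these sets, at cost
\[
O\Big(1+|C|^2/|P|+\sum_c\bE\big||C_c|-|R_c|\big|\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take a random maximum matching of $P$ and remove a half-edge. Join its partner to the left-over half-edge, if both exist. The result is a random maximum matching of the smaller pool, and at most one edge has been removed and one added.

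For (ii), reveal the partners of $C$, which does not change $\Phi$ on average. The expected number of elements of $C$ not matched into $P\setminus C$ is $O(1+|C|^2/|P|)$. Rejoin them to random remaining half-edges, using (i).

For (iii), condition on the sizes of the $R_c$. Delete a random surplus from each $C_c$, apply (ii), and then delete further random half-edges to make up the surplus of each $R_c$.
\end{proof}

Our systems will carry a \emph{partial colouring}, in which every vertex has either a colour or a list of colours. It is \emph{valid} if no edge is monochromatic and no list contains the colour of a neighbour. A half-edge on a coloured vertex has the colour of that vertex. The partial colouring has no effect on $\Phi$. It guides our choices, and certifies that $\Phi=0$ once all vertices are coloured and all pools are empty.

\section{Closing half-edges while colouring}\label{sec:batch}

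\subsection{Exploration process on a piece}

A \emph{piece} is a finite graph with a valid partial colouring and a set of \emph{active} half-edges on its uncoloured vertices. Each active half-edge $e$ gets an independent \emph{signal} $(v_e,c_e)$, uniform in $[0,1]\times[q]$. A clock $v$ runs from $0$ to $1$, and the piece evolves as follows.
\begin{itemize}
\item[1)] If the vertex of $e$ is uncoloured when $v=v_e$, then $c_e$ is removed from its list, and $e$ is \emph{absorbed}.
\item[2)] At any moment a \emph{rule} may colour some vertices from their lists, keeping the colouring valid. Their active half-edges that have not been absorbed are \emph{released}.
\end{itemize}
The rule may depend on the piece, on the signals absorbed so far and on independent coins. It must commute with permutations of the colours. It must also have a \emph{deadline} $v_*<1$, by which every active half-edge is absorbed or released.

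Consider a random piece with finitely many possible values, whose law is invariant under permutations of the colours. Let $\bar k$ be the expected number of active half-edges. Let $A(v)$ be the expected number absorbed by clock $v$, and put $a=A(v_*)$. The rule is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\inf_{0<v\leq v_*}\frac{A(v)}{2v-v^2}>a>0 .
\end{equation}
The main result of this section says that the signals can then be supplied by released half-edges of other pieces. Thus each absorption closes two half-edges.

\begin{proposition}\label{prop:wave}
Fix an admissible rule and $\eta>0$. Consider systems with a valid partial colouring and a single pool $P_0$ of size $O(N)$, which contain $N$ disjoint pieces with active half-edges in $P_0$. Suppose that no uncoloured vertex of a piece has an uncoloured neighbour outside it. Suppose also that the empirical law of the pieces tends to the given law as $N\to\infty$. For large $N$ we can pass, at cost $\eta N$, to a system such that:
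\begin{enumerate}
\item[(i)] the pieces are in the final states of independent runs of the rule, and the colouring is valid;
\item[(ii)] the only pool is $P_0$ with some active half-edges removed;
\item[(iii)] the remaining active half-edges are coloured, at most $(\bar k-2a+\eta)N/q$ in each colour.
\end{enumerate}
\end{proposition}

\subsection{A self-consistent delay}

Let $T_e\leq v_*$ be the clock at which the vertex of $e$ would be coloured if $v_e$ were reset to $1$. Then $T_e$ is independent of the signal of $e$, and $e$ is absorbed exactly when $v_e<T_e$. Therefore
\[
A(v)=\int_0^vH(u)\,du,\qquad\text{where}\quad H(u)=\bE|\{e:T_e>u\}| .
\]
Define an increasing bijection $V:[0,\infty)\to[0,1)$ by
\[
t=\int_0^{V(t)}\frac{dv}{\sqrt{A(v)/a-2v+v^2}} .
\]
This is possible because the radicand is at least a positive multiple of $v$ on $(0,v_*]$, by~\eqref{eq:admissible}, and equals $(1-v)^2$ on $[v_*,1)$. Put $t_*=V^{-1}(v_*)$ and $\Theta_e=V^{-1}(T_e)$.

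\begin{lemma}\label{lem:delay}
There is a random variable $\Lambda\in[0,t_*]$ with bounded density whose tail $S(t)=\bP(\Lambda>t)$ satisfies
\begin{equation}\label{eq:S}
2aS(t)=\bE\sum_e\big(1-e^{-(\Theta_e-t)^+}\big).
\end{equation}
If $\tau$ is an independent exponential variable of mean $1$, then $\tau+\Lambda$ has distribution function $V$.
\end{lemma}

\begin{proof}
We have $V(0)=V'(0)=0$ and $V''=H(V)/(2a)-1+V$ almost everywhere. Define $S=1-V-V'$. Then $S(0)=1$, $S=0$ on $[t_*,\infty)$, and $S-S'=H(V)/(2a)$. Solving backwards from $t_*$ gives $2aS(t)=\int_0^\infty e^{-s}H(V(t+s))\,ds$, which is~\eqref{eq:S}. In particular, almost everywhere,
\begin{equation}\label{eq:phi}
-2aS'(t)=\varphi(t):=\bE\sum_e e^{-(\Theta_e-t)}\mathbf 1_{\Theta_e>t},
\end{equation}
so $S$ is a tail function with bounded density. Finally, $V'=1-S-V$ with $V(0)=0$ is the equation that determines the distribution function of $\tau+\Lambda$.
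\end{proof}

\subsection{Proof of Proposition~\ref{prop:wave}}

We choose a small step $h>0$, then a large integer $J$, and then let $N\to\infty$.

\emph{The schedule.} Give each piece an independent uniform birth round $b\in[J]$. Its age at time $t$ is $t-bh$. Give each active half-edge independent copies $\tau_e,\Lambda_e$ of $\tau,\Lambda$ and a uniform colour $c_e$. Put $m_e=\lceil\tau_e/h\rceil$. The signal of $e$ arrives at age $m_eh+\Lambda_e$. Let $V_h$ be the distribution function of this age. It is continuous, and $V(t-h)\leq V_h(t)\leq V(t)$.

Run the rule with clock $V_h(t)$ at age $t$. The clocks of the signals are then exactly uniform, so the runs have the correct law. If the signal of $e$ is withheld, its vertex is coloured at an age $\Theta_e^h\in[\Theta_e,\Theta_e+h]$, which is independent of $(m_e,\Lambda_e,c_e)$.

\emph{The pools.} At time $ih$, split off from $P_0$ a pool $P_i$. It consists of the active half-edges with $b+m_e=i$ whose vertex is still uncoloured. For $j\geq0$, define three subsets of these half-edges:
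\begin{itemize}
\item $W_{i,j}$ contains those with $\Lambda_e>jh$ whose vertex is uncoloured at time $(i+j)h$;
\item $R_{i,j}$ contains the elements of $W_{i,j}$ with $\Lambda_e\leq(j+1)h$;
\item $C_{i,j+1}=W_{i,j}\setminus(R_{i,j}\cup W_{i,j+1})$, and $C_{i,0}=\emptyset$.
\end{itemize}
So $C_{i,j}$ consists of half-edges released during the preceding round.

Inductively, pool $i$ equals $W_{i,j}\cup C_{i,j}$ at time $(i+j)h$. Given the history up to that time, the elements of $W_{i,j}$ belong to $R_{i,j}$ independently with probability $1-S((j+1)h)/S(jh)$. Their signals have independent uniform colours, and different pools are independent. We apply Lemma~\ref{lem:expose}(iii) to join the elements of $C_{i,j}$ of colour $c$ to the elements of $R_{i,j}$ with $c_e=c$. What remains of the pool is $W_{i,j+1}\cup C_{i,j+1}$, as required.

If an element of $R_{i,j}$ is released before its signal arrives, we delete its new edge. Every other new edge joins a vertex of colour $c$ to a vertex that absorbs a signal of colour $c$. So the final colouring is valid. All pools other than $P_0$ are empty after a number of rounds that does not depend on $N$.

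\emph{The cost.} The splittings cost $o(N)$. The edge at $e$ is deleted only if $m_eh+\Lambda_e\in[\Theta_e^h,\Theta_e^h+h]$, so these deletions cost $O(hN)$.

Put $M=\lceil t_*/h\rceil+1$. A half-edge enters a new pool only if $m_e\leq M$. Hence the pools with $i\leq M$ or $i>J$ have expected total size $O(MN/J)$, and cost $O(M^2N/J)$.

Let $M<i\leq J$. By the law of large numbers, the sizes of $W_{i,j}$, $C_{i,j}$ and $R_{i,j}$, divided by $N/J$, tend in probability to
\begin{align*}
w_j&=S(jh)\,\bE\sum_e\mathbf 1_{(m_e+j)h<\Theta_e^h},\\
\gamma_j&=S(jh)\,(e^h-1)\,\bE\sum_e e^{-(\lceil\Theta_e^h/h\rceil-j)h}\mathbf 1_{\Theta^h_e>jh}\quad(j\geq1),\qquad\gamma_0=0,\\
r_j&=w_j\big(1-S((j+1)h)/S(jh)\big),
\end{align*}
where all three vanish if $S(jh)=0$. By symmetry, each colour has a share $1/q$ of $\gamma_j$ and of $r_j$. Let $h\to0$ with $j=\lceil t/h\rceil$. By~\eqref{eq:S} and~\eqref{eq:phi}, boundedly and for almost every $t$,
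\[
w_j\to2aS(t)^2,\qquad \gamma_j/h\to S(t)\varphi(t),\qquad r_j/h\to-2aS(t)S'(t)=S(t)\varphi(t).
\]
Dominated convergence on $[0,t_*]$ now gives
\[
\sum_j|\gamma_j-r_j|\to0\qquad\text{and}\qquad\sum_{j:\gamma_j>0}\frac{\gamma_j^2}{w_j+\gamma_j}\to0 .
\]
So the total cost is at most $\eta N/2$ if $h$ is small and $J$ is large.

Finally, $w_0\to2a$ as $h\to0$. The active half-edges that never leave $P_0$ are coloured, and there are $\bar k-w_0+O(M/J)$ of them per piece on average. By the law of large numbers and symmetry, (iii) holds whp. When it fails we delete the excess, at expected cost $o(N)$. \qed

\section{Subcritical pairs}\label{sec:pairs}

Consider a system with a valid partial colouring and a single pool of size $O(N)$, where $q$ divides $N$. A \emph{batch} is a set of $N$ uncoloured vertices whose neighbours are all coloured. Each of them has $d-1$ designated half-edges in the pool, and each list of size $q-1$ occurs $N/q$ times.

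We call $(q,d)$ \emph{subcritical} if there is $\theta<1$ with the following property. For every $\eta>0$ and large $N$, we can colour a batch validly at cost $\eta N$, so that at most $\theta N/q$ designated half-edges of each colour remain in the pool. No other pool is left, and nothing changes outside the batch.

\begin{theorem}\label{thm:sub}
If $(q,d)$ is subcritical, then whp $\chi(\G_{n,d})\leq q$.
\end{theorem}

We prove this in Section~\ref{sec:exact}. First we deduce the results of the introduction.

\subsection{Proof of Theorem~\ref{thm:general} and Corollary~\ref{cor:values}}

Let each vertex of the batch be a piece, with $k=d-1$ active half-edges. The rule colours the vertex when its list has one element, or at random from its list at the deadline. Before the deadline, $A(v)=\bE[\min(I,Y_q)]$, where $I\sim\Bin(k,v)$ is independent of $Y_q$. Moreover,
\[
\bE\Big[I-\frac{I(I+1)}{2k}\Big]=\frac{k-1}{2}(2v-v^2).
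\]
Since $\bP(I\geq1)\geq v$, condition~\eqref{eq:criterion} shows that the infimum of $\bE[\min(I,Y_q)]/(2v-v^2)$ over $(0,1]$ exceeds $(k-1)/2$. Choose $a$ strictly between these two numbers, and choose $v_*<1$ with $A(v_*)=a$. The rule is admissible and $k-2a<1$. By Proposition~\ref{prop:wave}, $(q,d)$ is subcritical, and Theorem~\ref{thm:general} follows.

For the corollary, put $b_i=\bE[\min(i,Y_q)]$. We have $b_i=i$ for $i\leq q-2$, and
\[
b_q\geq b_{q-1}=q-1-\frac{(q-1)!}{q^{q-2}},\qquad
b_i\geq\sum_{j=2}^{q-1}\frac qj-\frac q2\binom{q-1}{2}\Big(1-\frac2q\Big)^i .
\]
The last bound uses $\bE[Y_q]=\sum_{j=2}^{q-1}q/j$ and $\bP(Y_q>j)\leq\binom{q-1}2(1-2/q)^j$. Take $(q,d)=(4,8)$, $(5,12)$, $(6,17)$ or $(7,22)$. The value of $b_{q-1}$ gives~\eqref{eq:criterion} for $i=q-1,q$. The last bound gives it for $q<i\leq d-1$, with margins at least $0.23$, $0.32$, $0.13$ and $0.08$, respectively. The condition for $(4,7)$ is weaker than that for $(4,8)$. The matching lower bounds on $\chi$ follow from Theorem~\ref{thm:KPW}. \qed

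\subsection{Two rules on a path}

Now let $q=3$ and $d=5$. We first join the vertices of the batch into paths. We then use the lists along the paths to decide which vertices receive their signals first.

Fix a large integer $L$. Split off a pool with two half-edges of each vertex of the batch, and reveal its matching. This gives a union of cycles, whose expected number is $O(\log N)$. At cost $O(N/L)$, cut them into paths with $L$ vertices and delete the edges and designated half-edges at the left-over vertices within the batch. Those vertices are coloured from their lists. The lists appear along the paths in uniformly random order. So the empirical law of the paths tends in probability to that of a path with independent uniform lists of size $2$. Each vertex of a path still has two designated half-edges in the pool.

A \emph{segment} is a maximal subpath whose vertices have the same list. It has two proper colourings. Neighbouring segments have exactly one colour in common. A colouring of a segment \emph{threatens} a neighbour if it puts their common colour on the vertex next to that neighbour. A segment is \emph{insulating} if one of its colourings threatens no neighbour, and \emph{conducting} otherwise.

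Both rules \emph{propagate}, in the following sense. When a signal removes a colour from a list, that segment takes its only remaining colouring. When an uncoloured segment is threatened, it immediately takes the colouring that avoids the conflict. It then threatens its other neighbour exactly when it is conducting. After propagation no uncoloured segment is threatened, so the colouring is valid and every uncoloured segment still has both colourings available.

\begin{itemize}
\item[Rule 1.] The half-edges of the conducting segments are active, and the deadline is $v_1=9/10$. At the deadline, go through the conducting segments in random order. If a segment is uncoloured and has a half-edge that has not been absorbed, colour it at random and propagate.
\item[Rule 2.] The piece is the outcome of Rule 1. The half-edges of the uncoloured insulating segments are active. At a deadline $v_2$, chosen below, go through all segments in random order. If a segment is uncoloured, colour it at random and propagate.
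\end{itemize}
Let $A_1$ and $A_2$ be the corresponding functions $A$. Define
\[
s(v)=\frac{3(1-x^2)}{3-x^2}\ \text{ with }x=1-\frac{2v}3,\qquad
F_1(v)=\log(1+s(v)),\qquad F_2(v)=1-e^{-\frac{97}{188}s(v)} .
\]

\begin{lemma}\label{lem:paths}
For $i=1,2$, we have $2A_i'(v)/L\to F_i'(v)$ uniformly on $[0,v_i)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
We first compute on the doubly infinite path. The lengths $\ell$ of the segments are independent, with $\bP(\ell=j)=2\cdot3^{-j}$. So there are $2/3$ segments per vertex, and $\bE[y^\ell]=2y/(3-y)$. Given the lengths and all earlier lists, the colour that a segment shares with the next one is uniform in its list. Hence segments are conducting independently with probability $1/2$, and independently of the lengths.

Say that an active segment \emph{fires} at the first of its signals whose colour is in its list. It fires by clock $v$ with probability $1-\bE[x^{2\ell}]=s(v)$. If it is uncoloured when it fires, it gets a uniformly random colouring. An absorbed signal causes such a colouring with probability $2/3$. So the number of absorptions per vertex equals the number of these colourings per segment.

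\emph{Rule 1.} Call a conducting segment \emph{silent} if all its signals come before $v_1$ and have the colour outside its list. This has probability $\bE[(3/10)^{2\ell}]=6/97$. Conducting segments that are not silent and have not fired by $v_1$ are said to fire at the deadline, in the random order. After a change of time, the conducting segments thus have independent uniform firing times $s\in[0,1]$, and the process stops at $s_0=91/97$.

Fix a segment, and run the process only on the part of the path to its left. Let $p(s)$ be the probability that the segment is not threatened by time $s$. A threat requires the left neighbour to be conducting. Either that neighbour fires while uncoloured and takes the threatening colouring, or it is itself threatened before it fires. Therefore
\[
-p'(s)=\tfrac12\big(\tfrac12p(s)-(1-s)p'(s)\big),\qquad p(0)=1,
\]
and so $p(s)=(1+s)^{-1/2}$. While a segment is uncoloured, its two sides evolve independently. A segment that fires at time $s$ is therefore uncoloured with probability $p(s)^2$. The number of absorptions per vertex by clock $v$ is $\frac12\int_0^{s(v)}p(s)^2ds=F_1(v)/2$.

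\emph{Rule 2.} Define $\tilde p(s)$ in the same way, counting threats made under Rule 1 as well. Then $\tilde p(0)^2=p(s_0)^2=97/188$. A new threat must come from the nearest insulating segment on the left, and all conducting segments in between must be silent. They are all silent with probability $\sum_{j\geq0}2^{-j-1}(6/97)^j=97/188$. In that case the threat occurs exactly when the insulating segment fires while uncoloured and takes the threatening colouring. So $-\tilde p'=\frac12\cdot\frac{97}{188}\,\tilde p$. The number of absorptions per vertex is $\frac12\int_0^{s(v)}\tilde p(s)^2ds=F_2(v)/2$.

Under Rule 1, no influence passes an insulating segment. Under Rule 2, none passes a conducting segment that is not silent. So the history of a vertex is determined by an almost surely finite neighbourhood, which does not depend on $v$. Since $A_i'(v)=\bE|\{e:T_e>v\}|$, the ends of a finite path contribute $o(L)$ to it, uniformly in $v$.
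\end{proof}

\begin{lemma}\label{lem:numbers}
Let $\alpha_1=0.6352$ and $\alpha_2=0.366$. Then $\psi_i(v):=F_i(v)-\alpha_i(2v-v^2)\geq0$ on $[0,0.9]$.
\end{lemma}

\begin{proof}
Direct evaluation gives the following values, with the last two rows rounded down.
\[
\begin{array}{c|cccccccc}
v&0.2&0.3&0.4&0.5&0.6&0.7&0.8&0.9\\\hline
s(v)&\frac{84}{253}&\frac{27}{59}&\frac{156}{277}&\frac{15}{23}&\frac8{11}&\frac{483}{611}&\frac{264}{313}&\frac{63}{71}\\[2pt]
\psi_1&.0580&.0528&.0401&.0256&.0129&.0044&.0018&.0063\\
\psi_2&.0256&.0236&.0179&.0112&.0054&.0018&.0014&.0049
\end{array}
\]
The function $s=3-6/(3-x^2)$ is concave in $v$, and hence so are $F_1$ and $F_2$. Thus $\psi_i''\leq2\alpha_i$. Between consecutive columns, $\psi_i$ is therefore at least the smaller of the two values minus $\alpha_i/400$. This is positive, as $\alpha_1/400<0.0016$ and $\alpha_2/400<0.001$. On $[0,0.2]$, concavity gives $F_1(v)\geq1.43v\geq2\alpha_1v$ and $F_2(v)\geq0.78v\geq2\alpha_2v$.
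\end{proof}

\subsection{Proof of Theorem~\ref{thm:five}}

We have $F_1(v_1)=\log(134/71)\in(0.6351,0.6352)$. Since $F_2(0.9)>0.367$, we can choose $v_2<0.9$ with $F_2(v_2)=0.3655$. So $F_i(v_i)<\alpha_i$ for $i=1,2$. By Lemma~\ref{lem:paths}, $2A_i(v)/L=F_i(v)+o(1)v$ uniformly in $v$. Lemma~\ref{lem:numbers} then shows that both rules are admissible for large $L$.

Apply Proposition~\ref{prop:wave} with Rule 1. By the law of large numbers, the empirical law of the outcomes converges in probability, so we can apply it again with Rule 2. All vertices of the batch are now coloured. Up to an arbitrarily small error, the number of designated half-edges per vertex left in the pool is at most
\[
2-F_1(v_1)-F_2(v_2)<2-0.6351-0.3655=0.9994,
\]
and each colour accounts for at most a third of this bound. For the half-edges that were never active, the last assertion follows from the law of large numbers and symmetry. Hence $(3,5)$ is subcritical, with $\theta=0.9995$. Theorems~\ref{thm:sub} and~\ref{thm:KPW} complete the proof. \qed

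\section{From subcritical pairs to proper colourings}\label{sec:exact}

Throughout this section $(q,d)$ is subcritical and $\eps>0$ is small. A multigraph is \emph{colourable} if it has a proper $q$-colouring after its loops are deleted.

List the edges of $\CM_{n,d}$ in random order $e_1,e_2,\dots$, and orient them at random. Form $G(k,l)$ as follows. Delete the last $k$ edges. For each $i\leq l$, with $e_{2i-1}=(x,y)$ and $e_{2i}=(x',y')$, add the edges $xx'$ and $yy'$. We call these four edges a \emph{square}. Let further \emph{extra edges} arrive as a Poisson process of rate $1$, each with two independent uniform ends. Let $G_t(k,l)$ be the multigraph at time $t$.

Let $\Gamma$ be the multigraph on $[n]$ formed by the squares, and call its components \emph{blocks}. Let $\Gamma^+$ be $\Gamma$ together with the extra edges up to time $\eps n$.

\subsection{Exploration process on the whole graph}

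The next lemma is a crude form of the random walk bound of~\cite{CP}.

\begin{lemma}\label{lem:small}
The following hold uniformly for $l\leq\eps n$.
\begin{enumerate}
\item[(i)] For $1\leq j\leq n/10$, the component of a given vertex in $\Gamma^+$ has more than $j$ vertices with probability at most $(e^{10}\eps^{1/3})^j$.
\item[(ii)] The expected number of vertices in non-bipartite components of $\Gamma^+$ is $o(n)$.
\item[(iii)] Call a block \emph{bad} if it has more than $\log n$ vertices, or if it induces a non-colourable subgraph of $G_{\eps n}(k,l)$. The expected number of bad blocks is $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Explore the component one vertex at a time. In the first $n/10$ steps, an unexamined half-edge lies in a square with conditional probability at most $8\eps/d$. So the number of new vertices found in a step is dominated by $\xi=3\Bin(d,8\eps/d)+\Po(2\eps)$. With $z=\eps^{-1/3}$ we have $\bE[z^\xi]\leq e^{10}$. The first $j$ steps therefore find $j$ or more vertices with probability at most $(e^{10}/z)^j$. This proves (i), which allows us to ignore components with more than $\log n$ vertices.

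Say that a coincidence occurs when a newly revealed end of an edge lies on a vertex already found. Without coincidences, the component is a tree of squares and edges, and so is bipartite. A coincidence has probability $O(\log^2n/n)$, which gives (ii). For (iii), explore the block and then reveal the other edges inside it, counting each as a coincidence. If there is at most one coincidence, deleting one vertex leaves a bipartite graph. Two coincidences have probability $O(\log^4n/n^2)$.
\end{proof}

\begin{lemma}\label{lem:approx}
For every $\eta>0$, uniformly for $l\leq\eps n$,
\[
\bP\big(D(G_{\eps n}(0,l))>\eta n\big)\leq C\eps^{1/6}+o(1),
\]
where $C$ does not depend on $\eps$ or $\eta$.
\end{lemma}

\begin{proof}
Call a component $B$ of $\Gamma^+$ \emph{special} if $|B|\geq2$. By Lemma~\ref{lem:small}(i) and Markov's inequality, the sum of $|B|^2$ over special components is at most $\eps^{1/6}n$ with probability $1-O(\eps^{1/6})$. Given $\Gamma^+$, our graph is the completion of a system with one pool, which consists of the half-edges outside the squares. It suffices to show, for every small $\eta$, that on the above event we can reach $\Phi=0$ at expected cost $O(\eta n)$.

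To \emph{discard} a component means to delete its edges and half-edges and colour it arbitrarily. Discard all components that are not bipartite or have more than $K$ vertices. For a large constant $K$ this costs at most $\eta n$. Call the other isolated vertices \emph{plain}. Whp there are at least $0.9n$ of them. Call a half-edge \emph{open} if it is coloured and lies in the pool. Let $N\sim\eta^2n/K^2$ be a multiple of $q$. While at least $\eta n$ plain vertices are uncoloured, repeat the following round.
\begin{itemize}
\item[1)] Properly colour special components, one at a time, as long as one is available and every colour has at most $N/q-dK$ open half-edges. Then colour plain vertices, and delete $O(1)$ half-edges, so that every colour has exactly $N/q$ open half-edges.
\item[2)] Join the open half-edges to random partners, by Lemma~\ref{lem:expose}(ii). Discard every component that receives more than one new edge, together with these edges.
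\item[3)] Validly colour each special component that received an edge. Give each plain vertex that received an edge the list that omits the colour of its neighbour.
\item[4)] Complete these plain vertices to a batch of size $N$, using further plain vertices. Each added vertex has one spare half-edge. Delete one spare half-edge for each new edge deleted in step 2).
\item[5)] Colour the batch at cost $\eta N$, using subcriticality.
\end{itemize}
A round costs $O(\eta N+K^2N^2/(\eta n))=O(\eta N)$, and uses between $N$ and $3N$ plain vertices. At its end, every colour has at most $\theta N/q+Z$ open half-edges, where $Z$ is the sum of $d|B|$ over the special components that were hit.

Suppose that at least $n/2$ plain vertices are uncoloured. Then $\bE[Z]\leq d^2\eps^{1/6}N$. Moreover, $Z$ is bounded by a sum with this bound on its mean, whose terms are bounded and sampled without replacement. By Chebyshev's inequality, whp $Z\leq(1-\theta)N/(2q)$. If this fails we delete the excess, at expected cost $o(n)$. So step 1) of the next round can be carried out. It colours either all remaining special components, or special components with at least $(1-\theta)N/(3q)$ half-edges in total.

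The special components have at most $d\eps^{1/6}n$ half-edges. They are therefore exhausted after $O(\eps^{1/6}n+N)<0.4n$ plain vertices have been used. From then on $Z=0$, and the rounds can continue. When they stop, discard the remaining plain vertices. The total cost is $O(\eta n)$.
\end{proof}

\subsection{Removing the monochromatic edges}\label{sec:remove}

Consider maps $\sigma:[n]\to[q]\cup\{*\}$, where $*$ marks a deleted vertex. An edge $xy$ with $x\neq y$ \emph{rejects} $\sigma$ if $\sigma(x)=\sigma(y)\neq*$. A \emph{ban} $(x,c)\in[n]\times[q]$ rejects $\sigma$ if $\sigma(x)=c$. A family $\Omega$ of maps \emph{survives} a set of edges and bans if some member is rejected by none of them. It is \emph{$\lambda$-robust} if it survives $\Po(\lambda)$ uniformly random edges with probability greater than $1/2$.

\begin{lemma}\label{lem:block}
Let $n$ be large, let $\Omega$ be $\lambda$-robust with $1\leq\lambda\leq n$, and let $\beta_1,\dots,\beta_\kappa\in[q]$. Call $(x_1,\dots,x_\kappa)\in[n]^\kappa$ \emph{blocking} if there is no $\sigma\in\Omega$ and permutation $\pi$ of $[q]$ with $\sigma(x_i)\neq\pi(\beta_i)$ for all $i$. If the $x_i$ are independent and take each value with probability at most $C_1/n$, then they are blocking with probability $O(\kappa^6\lambda^{-3/2})$. The constant depends only on $q$ and $C_1$.
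\end{lemma}

\begin{proof}
Put $\mu=\sqrt{\lambda/7}$. We first show that $\Omega$ survives $\Po(\mu)$ uniform bans with probability at least $0.4$. For a nonempty family, let $\rho$ be the proportion of vertices at which all members take the same value in $[q]$. A uniform ban rejects all members with probability $p_1=\rho/q$. A uniform edge does so with probability $p_2\geq\rho^2/q-\rho/n$. If $\rho\leq q/(10\mu)$, then $\mu p_1\leq0.1$. Otherwise $\lambda p_2\geq\lambda\rho^2/(2q)\geq\mu p_1$. Let $f(t)$ be the probability that $\Omega$ survives $\Po((1-t)\mu)$ bans and $\Po(t\lambda)$ edges. Applying these bounds to the surviving family gives
\[
f'(t)=\bE[(\mu p_1-\lambda p_2)\mathbf 1_{\text{survival}}]\leq0.1,
\]
so $f(0)\geq0.4$.

Since $q\geq3$, for any $\sigma$ and any two coordinates some $\pi$ satisfies both conditions. So we may assume that $\kappa\geq3$. Let $s=\lfloor c_1\mu/\kappa\rfloor$, where $c_1$ is a small constant. We may also assume that $s\geq\kappa$, as the bound is trivial otherwise.

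Fix the values $x_J$ on a set $J$ of at most two coordinates, and sample $s$ independent copies of each other $x_i$. We claim that these samples contain a blocking tuple extending $x_J$ with probability less than $1/2$. Suppose not. For each $\pi$, repeat the sampling a bounded number of times, and ban $\pi(\beta_i)$ at every copy of $x_i$. With probability at least $0.9$ we find a blocking tuple for every $\pi$. Then $\Omega$ does not survive, because every $\sigma$ satisfies the conditions on $J$ for some $\pi$. If $c_1$ is small, then with probability at least $0.9$ these $O(\kappa s)$ bans can be obtained from $\Po(\mu)$ uniform bans by rejection sampling. This contradicts $f(0)\geq0.4$.

Let $u_j$ be the largest conditional probability of blocking given the values of $j$ coordinates. For $j\leq2$, take $x_J$ attaining $u_j$. Let $X$ be the proportion of blocking tuples among the $s^{\kappa-j}$ sampled ones. Then $\bE[X]=u_j$. Grouping pairs of tuples by the number of samples they share gives $\mathrm{Var}(X)\leq u_j\sum_{i\geq1}\binom{\kappa-j}{i}s^{-i}u_{j+i}$. By the claim and the second moment inequality, $\mathrm{Var}(X)\geq u_j^2$. Hence, with $y=\kappa/s\leq1$,
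\[
u_j\leq\sum_{i\geq1}\frac{y^i}{i!}\,u_{j+i}\qquad(j=0,1,2).
\]
This gives in turn $u_2\leq2y$, $u_1\leq3y^2$ and $u_0\leq5y^3=O(\kappa^6\lambda^{-3/2})$.
\end{proof}

\begin{lemma}\label{lem:exact}
Fix $\delta>0$. Uniformly for $\delta n\leq k\leq\eps n$ and $l\leq\eps n$, the multigraph $G(k,l)$ is colourable with probability at least $1-C\eps^{1/6}-o(1)$.
\end{lemma}

\begin{proof}
Write $G_t=G_t(k,l)$, and let $r=\lceil\eta n\rceil$ with $\eta$ small. List the blocks in uniformly random order $B_1,\dots,B_b$. Let $t_j$ be the supremum of the times $t\leq\eps n$ at which $G_t$ is colourable after deleting at most $r$ of $B_1,\dots,B_j$. If there is no such time, put $t_j=0$. Set $\Delta_j=t_j-t_{j-1}$, and $\Delta_j=0$ for $j>b$. By Lemma~\ref{lem:approx}, $t_b=\eps n$ with probability at least $1-C\eps^{1/6}-o(1)$. We show that $t_b-t_0$ is small.

Condition on the graph process and on the set $\{B_1,\dots,B_j\}$, and fix at most $r$ blocks whose deletion attains $t_j$. If $\Delta_j>0$, then $B_j$ is one of them. Hence
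\begin{equation}\label{eq:rare}
\bP(\Delta_j>0)\leq\min(1,r/j).
\end{equation}

Next condition on $\Gamma$ and the order of the blocks, and put $B=B_j$. Let $\Omega_t$ be the family of maps that are rejected by no edge of $G_t$, and whose deleted vertices are exactly $B$ together with at most $r$ of $B_1,\dots,B_{j-1}$. This family does not depend on the edges that meet $B$. Let $\zeta$ be the first time at which $\Omega_t$ is not $\lambda$-robust, capped at $\eps n$. The families decrease with time, and $\Omega_t\neq\emptyset$ for $t<t_j$. By the strong Markov property,
\begin{equation}\label{eq:after}
\bP(t_j>\zeta+i\lambda)\leq2^{-i}\qquad(i\geq1).
\end{equation}

Now condition on all edges of $G_{\eps n}$, with their arrival times, except for the outer ends of the edges that leave $B$. Let $\kappa$ be the number of these edges. Suppose that $B$ is not bad, and fix a proper colouring of it. The outer ends of the extra edges are independent and uniform outside $B$. The other outer ends are sampled without replacement from the half-edges outside $B$ that are not yet accounted for. There are at least $2k-d\log n\geq\delta n$ such half-edges; this is why we deleted $k$ edges. As at most $d\log n$ are sampled, the joint law is at most twice the law of sampling with replacement.

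If $\zeta>0$, the family just before time $\zeta$ is $\lambda$-robust. Apply Lemma~\ref{lem:block} to it, taking for $\beta_i$ the colours of the inner ends. Except with probability $O(\kappa^6\lambda^{-3/2})$, some member extends to $B$, and then $t_{j-1}\geq\zeta$. Also $\bE[\kappa^6]=O(|B|^6)$. Taking $\lambda=y^{0.9}$ and using~\eqref{eq:after}, we obtain
\[
\bP(\Delta_j>y,\ B\text{ is not bad})=O(|B|^6y^{-1.35})\qquad(1\leq y\leq n).
\]
By Lemma~\ref{lem:small}(i), $\bE\sum_j|B_j|^6=O(n)$. So the sum of $\Delta_j^{5/4}$ over the blocks that are not bad has expectation $O(n)$, with a constant independent of $\eta$. By Lemma~\ref{lem:small}(iii), the bad blocks contribute $o(n)$ to $\bE\sum_j\Delta_j$. H\"older's inequality and~\eqref{eq:rare} give
\[
\bE[t_b-t_0]\leq O(n^{4/5})\Big(\sum_{j\leq n}\min(1,r/j)\Big)^{1/5}+o(n)=O\big((\eta\log(1/\eta))^{1/5}n\big).
\]
Since $\eta$ is arbitrary, Markov's inequality shows that $t_0>0$ with the stated probability. In that case $G(k,l)$ is colourable.
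\end{proof}

\subsection{A switching inequality}\label{sec:switch}

Let $P(k,l)$ be the probability that $G(k,l)$ is colourable. We show that a bounded number of squares compensates for a deleted edge.

\begin{lemma}\label{lem:switch}
There are $c_0>0$ and $C_0\geq1$, depending only on $d$, such that for $k,l\leq c_0n$,
\[
P(k+1,l)-P(k,l)\leq C_0\big(P(k,l)-P(k,l+1)\big)+O(n^{-2}).
\]
\end{lemma}

\begin{proof}
Put $m=dn/2$. Fix a vertex set, and reveal $\CM_{n,d}$ one edge at a time, always starting from the side of the cut with more unmatched half-edges. When $y$ half-edges remain, the next edge crosses the cut with probability at most $y/(2y-2)$. So at least $(1-c)m$ edges cross with probability at most $2^{-(1-o_c(1))m}$, where $o_c(1)\to0$ as $c\to0$. Since $m\geq3n/2$, we can take a union bound over all cuts when $c$ is small. The number of loops has bounded mean and variance. Hence, with probability $1-O(n^{-2})$, every cut has at most $(1-c)m$ edges and there are at most $cm/4$ loops. Call this event $\mathcal E$.

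Let $G=G(k,l)$, $e=e_{2l+1}=(x,y)$ and $e'=e_{2l+2}=(x',y')$. Let $G'$ be obtained by switching $e,e'$ to $xx',yy'$. Then $G-e$ has the law of $G(k+1,l)$, and $G\cup G'=G(k,l+1)$. The pair $(G,G')$ is exchangeable.

Suppose that $\mathcal E$ holds and that $G-e$ is colourable but $G$ is not. Fix a colouring of $G-e$, without looking at which edge is $e'$. It gives $x$ and $y$ the same colour. Apart from loops, at most $k+1$ edges of $\CM_{n,d}$ lie inside this colour class. If $c_0$ is small, then at least $cm/2$ edges of $G$ outside the squares have no end in the class. So $e'$ is such an edge with conditional probability at least $c/2$, and then $G'$ is colourable. Therefore
\begin{align*}
\tfrac c2\big(P(k+1,l)-P(k,l)-O(n^{-2})\big)&\leq\bP(G'\text{ is colourable and }G\text{ is not})\\
&=\bP(G\text{ is colourable and }G'\text{ is not})\\
&\leq P(k,l)-P(k,l+1).\qedhere
\end{align*}
\end{proof}

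\subsection{Proof of Theorem~\ref{thm:sub}}

Let $\eps<c_0$ be small, and put $\delta=\eps/(4C_0)$. For $0\leq t\leq2\delta$, let $\Pi(t)=\bE[P(k,l)]$, where $k\sim\Po(tn)$ and $l\sim\Po(C_0tn)$ are independent. Set $P(k,l)=0$ when $G(k,l)$ is undefined. Except with exponentially small probability we have $k,l\leq\eps n$. By Lemma~\ref{lem:switch}, uniformly in $t$,
\[
\Pi'(t)=n\,\bE\big[P(k+1,l)-P(k,l)-C_0\big(P(k,l)-P(k,l+1)\big)\big]\leq o(1).
\]
At $t=2\delta$ we have $k\geq\delta n$ whp. Lemma~\ref{lem:exact} therefore gives
\[
\bP(\CM_{n,d}\text{ is colourable})=\Pi(0)\geq\Pi(2\delta)-o(1)\geq1-C\eps^{1/6}-o(1).
\]
Since $\eps$ is arbitrary, $\CM_{n,d}$ is colourable whp. Conditioning on simplicity gives the same for $\G_{n,d}$. \qed

\end{document}
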